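\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{teor}{Theorem}[section]
\newtheorem{lem}[teor]{Lemma}
\newtheorem{prop}[teor]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[teor]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[teor]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Uniqueness for nonlinear diffusions with time-dependent coefficients and measure data, and well-posedness in Wasserstein spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that nonnegative finite-mass solutions of $\partial_t u=\dv(A|\nabla u^m|^{p-2}\nabla u^m)$, with $p\ge2$, $m\ge1$ and $m(p-1)>1$, are determined by their initial measure. The coefficient $A$ is only measurable in time. It may be measurable in space if $p=2$, and it is scalar and continuous in space if $p>2$. These time-dependent gradient flows are therefore well posed in the Wasserstein space without any convexity assumption. For $p=2$, every solution is asymptotic to the unique fundamental solution of the same mass. We also settle two classical questions for constant coefficients. Every nonnegative solution of the degenerate $p$-Laplacian evolution is determined by its initial trace, with no growth condition, and the porous medium equation has at most one finite-mass solution for each signed measure. The proof is a blow-up at almost every point of the initial measure, followed by a Liouville theorem for pairs of solutions.
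\end{abstract}

\section{Introduction}

This paper deals with the Cauchy problem
\begin{align}
\partial_t u&=\dv\big(A(t,x,|u|)\,|\nabla u^m|^{p-2}\nabla u^m\big),\qquad t>0,\ x\in\R^d,\label{eq}\\
u(0)&=\mu,\label{ic}
\end{align}
where $\mu$ is a measure, $p\ge2$, $m\ge1$, $m(p-1)>1$, and the uniformly elliptic matrix $A$ is merely measurable in time. Our goal is to prove that $\mu$ determines the solution. It follows that \eqref{eq} defines a continuous evolution on the whole Wasserstein space $\mathscr P_q(\R^d)$, $q=p/(p-1)$, of probability measures with finite $q$-th moment.

For $p=2$, equation \eqref{eq} includes
\begin{equation}\label{fil}
\partial_t\rho=\dv\big(B(t,x)\nabla P(t,\rho)\big)
\end{equation}
with a pressure $P$ of power type. If $B$ is symmetric and $P=z\partial_zH-H$, this is formally the gradient flow of the time-dependent internal energy $\int H(t,\rho)\,dx$ for the Wasserstein distance of the metric $B^{-1}$. For $p>2$, one obtains the flows of power energies in $\mathscr P_q$. This point of view comes from Otto \cite{Otto} and was developed in \cite{AGS,Agueh}.

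In \cite{FV}, Ferreira and Valencia-Guevara extended the metric theory of \cite{AGS} to time-dependent functionals, in order to obtain well-posedness and asymptotic behavior for PDEs with time-dependent coefficients. They solved \eqref{fil} for $B=I$, assuming displacement convexity and bounds on $\partial_tH$. Other existence results for nonautonomous problems are in \cite{PT,RMS,GPT}, and Lisini \cite{Lisini} treated matrices $B(x)$. In this theory, uniqueness from a general measure is derived from a contraction estimate in the Wasserstein distance. Such an estimate requires convexity and a Riemannian-like structure (see \cite{MS,OS}), and none is available when $B$ is rough or $p\neq2$. The $L^1$-contraction principle \cite{OttoL1} needs no convexity. However, it applies only if $u(t)-v(t)\to0$ in $L^1$ as $t\to0$, whereas for measure data this convergence is known only in the weak sense.

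Uniqueness for measure data is also an old question in PDE theory. Widder \cite{Widder} proved it for nonnegative solutions of the heat equation, and Aronson \cite{Aronson} for linear equations with measurable coefficients. For nonnegative solutions of the porous medium equation it is due to Pierre \cite{Pierre} and Dahlberg and Kenig \cite{DK}; see \cite{GMP} for manifolds. Pierre's method uses the monotonicity in time of the Newtonian potential of the solution. It thus relies on the sign of the solution and on an elliptic operator that is linear and independent of time.

For the $p$-Laplacian evolution with $p>2$, DiBenedetto and Herrero \cite{DH} proved that every nonnegative solution has an initial trace and characterized the possible traces. They obtained uniqueness when the data are attained in $L^1_{loc}$. Kamin and V\'azquez \cite{KV} proved uniqueness for a Dirac mass. To our knowledge, the case of a general measure in several dimensions has remained open, as have the porous medium problems with signed measures or with measurable coefficients $B(t,x)$.

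Here we solve these three problems. Under the assumptions \textbf{A1} to \textbf{A4} of Section \ref{s2}, any two nonnegative finite-mass solutions with initial measures $\mu_u,\mu_v$ satisfy
\[
\int_{\R^d}(u(t)-v(t))^+\,dx\le(\mu_u-\mu_v)^+(\R^d),
\]
and \eqref{eq}--\eqref{ic} is well posed in $\mathscr P_q(\R^d)$ (Theorem \ref{T1}). For $p=2$, solutions of equal mass merge in $L^1$ as $t\to\infty$, however the coefficients oscillate (Theorem \ref{T2}). Theorem \ref{T3} is the Widder theorem for the $p$-Laplacian, and Theorem \ref{T4} covers signed measures.

All the uniqueness statements follow from one fact, Theorem \ref{trace}: \emph{the initial trace of the maximum of two nonnegative solutions is the maximum of their traces}. The maximum is a subsolution whose defect is a locally finite measure. Hence the defect disappears when we blow up at almost any point of the initial measure. In the limit we find two solutions whose maximum is again a solution, and we prove that they are ordered. For $p=2$ this follows from a logarithmic estimate. For $p>2$ that estimate degenerates at critical points, and the strong comparison principle is not available. We then compare one solution with all the dilations of the other. At almost every point where the latter is positive, either its time derivative compensates for the degeneracy or its dilations increase strictly.

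Several ingredients are borrowed. Vasseur \cite{Vasseur} used the vanishing of a defect measure under blow-up to obtain strong traces for conservation laws. Tangent measures are due to Preiss \cite{Preiss}, the logarithmic estimate to Moser \cite{Moser}, and monotonicity under dilations to B\'enilan and Crandall \cite{BC}. Damascelli and Sciunzi \cite{DS} observed, for elliptic equations, that a nonvanishing right-hand side controls negative powers of the gradient. The growth estimates in Section \ref{s3} are those of \cite{BCP,DH}, proved here for our class of coefficients.

The paper is arranged as follows. Section \ref{s2} contains the assumptions, the notion of solution and the regularity results that we quote. Section \ref{s3} gives a priori estimates and constructs solutions. The Liouville theorems are proved in Section \ref{s4} and the trace theorem in Section \ref{s5}. The applications are in Section \ref{s6}.

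\section{Weak formulation and assumptions}\label{s2}

Fix $p\ge2$ and $m\ge1$ with $(m,p)\ne(1,2)$, and set
\[
q=\frac{p}{p-1},\qquad \sigma=m(p-1)-1>0,\qquad \kappa=d\sigma+p .
\]
We write $u^m=|u|^{m-1}u$, $a\vee b=\max\{a,b\}$ and $\jp x=1\vee|x|$. For measures, $\mu\vee\mu'=\mu+(\mu'-\mu)^+$. Gradients are taken in $x$ only.

\subsection{Notion of solution}

The coefficient is a Borel map $A:(0,\infty)\times\R^d\times[0,\infty)\to\R^{d\times d}$. We assume the following, for some $\Lambda\ge1$.

\begin{description}
\item[A1.-] $|A|\le\Lambda$ and $A\xi\cdot\xi\ge\Lambda^{-1}|\xi|^2$ for all $\xi\in\R^d$.
\item[A2.-] $|A(t,x,z)-A(t,x,z')|\le\Lambda|\log z-\log z'|$ for $z,z'>0$.
\item[A3.-] If $p>2$, then $A=a(t,x)I$ with $a$ scalar.
\item[A4.-] If $p>2$, then $\sup_{0<t<1}|a(t,y)-a(t,x)|\to0$ as $y\to x$, for every $x$.
\end{description}

Sections \ref{s3} and \ref{s4} use only \textbf{A1} to \textbf{A3}. These three conditions are preserved, with the same $\Lambda$, by the scalings
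\begin{equation}\label{scal}
u\longmapsto h^{-1}u(t_0+h^{-\sigma}r^pt,\ x_0+rx),\qquad h,r>0 .
\end{equation}

\begin{defn}
Let $u$ be continuous in an open set of space-time, with $\nabla u^m\in L^p_{loc}$, and put $F_u=A(t,x,|u|)|\nabla u^m|^{p-2}\nabla u^m$. We call $u$ a \emph{solution} if $\partial_tu=\dv F_u$ in distributions. We call it a \emph{subsolution} if $u\ge0$ and $\partial_tu=\dv F_u-\nu_u$ for a Radon measure $\nu_u\ge0$, its \emph{defect}. A Radon measure $\mu_u$ is the \emph{trace} of $u$ if $\int u(t)\zeta\,dx\to\int\zeta\,d\mu_u$ as $t\to0$, for all $\zeta\in C_c(\R^d)$.
\end{defn}

Unless otherwise stated, the open set is $(0,T)\times\R^d$ with $T\le\infty$. Fix $\zeta_0\in C_c^\infty(B_2)$ with $0\le\zeta_0\le1$ and $\zeta_0=1$ on $B_1$, and consider the equivalent norms
\[
[f]_R=\sup_{\varrho\ge R}\varrho^{-\kappa/\sigma}\int|f(x)|\,\zeta_0(x/\varrho)\,dx,\qquad R\ge1 .
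\]
A solution is \emph{tempered} if $\sup_t[u(t)]_1<\infty$ and $\jp x^{-p/\sigma}u$ is bounded on $(s,T)\times\R^d$ for each $s>0$. It has \emph{finite mass} if $\sup_t\|u(t)\|_{L^1}<\infty$ and $u$ is bounded on $(s,T)\times\R^d$ for each $s>0$. Finite-mass solutions are tempered.

When $A=I$, the dilations
\[
D_ku(t,x)=k\,u(k^\sigma t,x),\qquad k>0,
\]
map solutions to solutions and multiply the trace by $k$. We say that $u\ge0$ is \emph{$D$-monotone} if $D_ku$ is nondecreasing in $k$, that is, if $t^{1/\sigma}u$ is nondecreasing in $t$.

\subsection{Known regularity results}

We use three standard results. The first two concern weak solutions of
\begin{equation}\label{struct}
\partial_tu=\dv F,\qquad F\cdot\nabla u^m\ge c_*\big(|\nabla u^m|^p+|F|^q\big),\qquad \nabla u^m\in L^p_{loc},
\end{equation}
where $c_*>0$. The inequality is equivalent to the usual coercivity and growth conditions. It holds for solutions of \eqref{eq} with $c_*=c_*(p,\Lambda)$.

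\begin{description}
\item[R1.-] (H\"older estimate \cite{PV,DiB,Liao,BDLS}.) If \eqref{struct} holds and $|u|\le K$ in $(-1,0]\times B_1$, then $u$ is H\"older continuous in $[-\frac12,0]\times B_{1/2}$. The exponent and the norm are controlled in terms of $d,m,p,c_*,K$.
\item[R2.-] (Expansion of positivity \cite[Ch.~4]{DGV}, \cite{FS}.) There are $b_1,b_2>0$, depending on $d,m,p,c_*$, with the following property. If $u\ge0$ satisfies \eqref{struct} in $(0,\infty)\times\R^d$ and $u(s)\ge M>0$ on $B_r(y)$, then $u(s+b_1M^{-\sigma}r^p)\ge b_2M$ on $B_{2r}(y)$.
\item[R3.-] (Gradient bound \cite{Misawa,KM}.) If $p>2$ and $c(t,x)>0$ is locally H\"older continuous, then weak solutions of $\partial_tw=\dv(c|\nabla w|^{p-2}\nabla w)$ have locally bounded gradient.
\end{description}

\begin{rem}\label{pos}
Let $u\not\equiv0$ be continuous and as in \textbf{R2}. If $u(s,y)>0$, then $u(t,y)>0$ for all $t>s$: take $r$ small and define $M$ by $b_1M^{-\sigma}r^p=t-s$. Iterating \textbf{R2}, we also see that $u(t)$ is positive on any given ball for all large $t$.
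\end{rem}

\section{A priori estimates}\label{s3}

\subsection{Subsolutions}

Let $w$ be continuous, with $\nabla w\in L^p_{loc}$ and $\partial_tw=\dv G+\nu$, where $G\in L^q_{loc}$ and $\nu$ is a signed Radon measure. If $\phi$ is $C^1$ and piecewise $C^2$, then
\begin{equation}\label{chain}
\partial_t\phi(w)=\dv(\phi'(w)G)-\phi''(w)\,G\cdot\nabla w+\phi'(w)\nu .
\end{equation}
For $\phi\in C^2$ this follows by mollifying in space and time, since the mollifications of $w$ converge locally uniformly. The general case follows by approximating $\phi$, because $\nabla w=0$ a.e.\ on level sets. If we only know that $\nabla w^m\in L^p_{loc}$, then \eqref{chain} holds in $\{w>0\}$. It therefore holds everywhere when $\phi$ is constant on $(-\infty,\eps]$ for some $\eps>0$.

Let $f$ be a subsolution and $\gamma>0$. Take $\phi'(z)=(z^\gamma-\eps)^+$, test with $\eta^p$, use Young's inequality and let $\eps\to0$. This gives
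\begin{equation}\label{energy}
\int_0^t\!\!\int_{\{f>0\}}\eta^pf^{\gamma-m}|\nabla f^m|^p\le C_\gamma\int_0^t\!\!\int\big(f^{1+\gamma}|\partial_t\eta^p|+f^{1+\gamma+\sigma}|\nabla\eta|^p\big)
\end{equation}
for every compactly supported Lipschitz function $\eta\ge0$.

Next, let $f,g$ take values in a compact interval $J\subset(0,\infty)$, and put
\[
w=f-g,\qquad G=F_f-F_g,\qquad S=|\nabla f|+|\nabla g| .
\]
The flux $(mz^{m-1})^{p-1}A(t,x,z)|\xi|^{p-2}\xi$ is Lipschitz in $z\in J$ with constant $C|\xi|^{p-1}$. The standard inequalities for $|\xi|^{p-2}\xi$ and Young's inequality give
\begin{equation}\label{lin}
|G|\le C\big(S^{p-2}|\nabla w|+S^{p-1}|w|\big),\qquad G\cdot\nabla w\ge cS^{p-2}|\nabla w|^2-CS^pw^2,
\end{equation}
with constants depending on $J,m,p,\Lambda$. Here $S^{p-2}=1$ if $p=2$.

\begin{lem}\label{kato}
If $u$ is a solution, then $u^+$, $u^-$ and $|u|$ are subsolutions. If $f$ and $g$ are subsolutions, so is $f\vee g$.
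\end{lem}

\begin{proof}
Let $u$ be a solution or a subsolution. Apply \eqref{chain} to convex functions $\phi$ equal to $\eps$ on $(-\infty,\eps]$ and such that $\phi'\uparrow1_{(\eps,\infty)}$. Since $F_u\cdot\nabla u\ge0$ in $\{u>0\}$, the function $u\vee\eps$ is a subsolution. Letting $\eps\to0$, so is $u^+$. If $u$ is a solution, then so is $-u$, and hence $u^-$ is a subsolution. Since $|u|=u^+\vee u^-$, it remains to prove the last assertion.

By the same truncation we may suppose that $f,g\ge\eps$. Take $\phi(0)=0$ and $\phi'(z)=\min\{z^+/\delta,1\}$. Then
\[
\partial_t(g+\phi(w))-\dv(F_g+\phi'(w)G)=-\phi''(w)G\cdot\nabla w-\phi'(w)\nu_f-(1-\phi'(w))\nu_g .
\]
By \eqref{lin}, the right-hand side is locally at most $C\delta S^p$. Let $\delta\to0$ and note that $F_g+1_{\{w>0\}}G=F_{f\vee g}$.
\end{proof}

\subsection{Growth estimates and traces}

\begin{prop}\label{apriori}
There are $c_0,C>0$, depending only on $d,m,p,\Lambda$, with the following property. Let $u$ be a tempered solution and let $N>0$ satisfy $\limsup_{t\to0}[u(t)]_R\le N$. Then, for $t<\min\{T,c_0N^{-\sigma}\}$ and $\varrho\ge R$,
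\begin{gather}
[u(t)]_R\le2N,\qquad |u(t,x)|\le CN^{p/\kappa}t^{-d/\kappa}(R\vee|x|)^{p/\sigma},\label{sup}\\
\int_0^t\!\!\int_{B_\varrho}|F_u|\le C(N^\sigma t)^{1/\kappa}N\varrho^{1+\kappa/\sigma}.\label{flux}
\end{gather}
\end{prop}

\begin{proof}
Replacing $u$ by $R^{-p/\sigma}u(t,Rx)$, we may take $R=1$. Write $n=n(t)=\sup_{s\le t}[u(s)]_1$.

\emph{Step 1.} For $0<\delta<t$, the number
\[
\Phi=\sup\big\{(s-\delta)^{d/\kappa}\jp y^{-p/\sigma}|u(s,y)|:\ \delta<s\le t,\ y\in\R^d\big\}
\]
is finite. If $\Phi>0$, choose $(s,y)$ at which the expression exceeds $\Phi/2$, and put
\[
M=|u(s,y)|,\qquad r=\min\{\jp y,\ (M^\sigma(s-\delta)/2)^{1/p}\}.
\]
Then $|u|\le CM$ on $(s-M^{-\sigma}r^p,s]\times B_r(y)$. By \eqref{scal} and \textbf{R1}, we have $|u(s)|\ge M/2$ on $B_{cr}(y)$. Hence $Mr^d\le Cn\jp y^{\kappa/\sigma}$. The two possible values of $r$ give $\Phi\le Cnt^{d/\kappa}$ and $\Phi\le Cn^{p/\kappa}$, respectively. Letting $\delta\to0$, we get
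\begin{equation}\label{st1}
|u(s,y)|\le Cn^{p/\kappa}s^{-d/\kappa}\jp y^{p/\sigma}\quad\text{for }s\le t,\qquad\text{provided that }n^\sigma t\le1 .
\end{equation}

\emph{Step 2.} Suppose that $n^\sigma t\le1$, $s\le t$ and $\varrho\ge1$. Let $K$ be the supremum of $|u|$ on $(s/4,s)\times B_{2\varrho}$. By \eqref{st1}, $K^\sigma s\le C(n^\sigma s)^{p/\kappa}\varrho^p$. We use \eqref{energy} with $f=|u|$ and $\gamma=\sigma/(p-1)$, for which $\gamma-m=1-q$, and find
\begin{equation}\label{kin}
\int_{s/2}^s\int_{B_\varrho\cap\{u\neq0\}}|F_u|^q|u|^{1-q}\le CK^\gamma n\varrho^{\kappa/\sigma}.
\end{equation}
Since $\gamma/q=\sigma/p$, H\"older's inequality yields
\[
\int_{s/2}^s\int_{B_\varrho}|F_u|\le C(K^\sigma s)^{1/p}n\varrho^{\kappa/\sigma}\le C(n^\sigma s)^{1/\kappa}n\varrho^{1+\kappa/\sigma}.
\]
Summing over $s=2^{-i}t$ gives \eqref{flux} with $n$ in place of $N$.

\emph{Step 3.} Apply Step 2 to $u(s+\cdot)$ and test the inequality for $|u|$ with $\zeta_0(\cdot/\varrho)$. We obtain
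\[
n(t)\le n(s)+C\big(n(t)^\sigma(t-s)\big)^{1/\kappa}n(t)\qquad\text{whenever }n(t)^\sigma(t-s)\le1 .
\]
As $n$ is bounded and nondecreasing, it is continuous. Also $n(0^+)\le N$. If $n(t)=2N$ for some $t\le c_0N^{-\sigma}$, then letting $s\to0$ gives $2N\le N+Cc_0^{1/\kappa}N$, which is false for small $c_0$. Thus $n(t)<2N$ in this range, and Steps 1 and 2 conclude the proof.
\end{proof}

If $u$ has finite mass and $\|u(t)\|_{L^1}\le M$, we take $N=MR^{-\kappa/\sigma}$ and $\varrho=R\to\infty$ to get
\begin{equation}\label{glob}
\|u(t)\|_{L^\infty}\le CM^{p/\kappa}t^{-d/\kappa},\qquad \int_0^t\!\!\int_{\R^d}|F_u|\le CM(M^\sigma t)^{1/\kappa}.
\end{equation}

Let $f$ be a finite maximum of positive or negative parts of tempered solutions. For $0\le\zeta\in C^1_c(\R^d)$ and small $t$, the function $\int f(t)\zeta+\int_0^t\!\int F_f\cdot\nabla\zeta$ is bounded and nonincreasing. Hence $f$ has a trace, and
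\begin{equation}\label{id}
\int f(t)\zeta\,dx+\int_0^t\!\!\int F_f\cdot\nabla\zeta+\int_{(0,t)\times\R^d}\zeta\,d\nu_f=\int\zeta\,d\mu_f .
\end{equation}
In particular, $\nu_f$ is finite on $(0,t)\times B_\varrho$, and every tempered solution has a trace. For finite-mass solutions, \eqref{glob} extends \eqref{id} to all bounded Lipschitz $\zeta$. Taking $\zeta=1$ with $f=v$ and $f=u\vee v$, we see that nonnegative finite-mass solutions conserve mass, and that
\begin{equation}\label{L1}
t\longmapsto\int(u(t)-v(t))^+dx\quad\text{is nonincreasing.}
\end{equation}
Cut-off functions give, for such solutions,
\begin{equation}\label{tight}
\int_{|x|>R}u(t)\,dx\le\mu_u(\{|x|>R/2\})+CR^{-1}M(M^\sigma t)^{1/\kappa}.
\end{equation}

\subsection{Limits and construction of solutions}

\begin{lem}\label{limits}
Let $f_j$ be subsolutions for coefficients $A_j$ with the same $\Lambda$. Suppose that $f_j\to U$ locally uniformly and $\nu_{f_j}\to0$ on compact sets. Then $\nabla f_j^m$ is bounded in $L^p_{loc}$, and $U$ satisfies \eqref{struct} for some $F$. If $A_j=A$ for all $j$, or if $A_j\to A=I$ locally uniformly, then $U$ is a solution for $A$.
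\end{lem}

\begin{proof}
The bound is \eqref{energy} with $\gamma=m$. Along a subsequence, $\xi_j:=\nabla f_j^m\rightharpoonup\xi:=\nabla U^m$ in $L^p_{loc}$ and $F_j:=F_{f_j}\rightharpoonup F$ in $L^q_{loc}$. Thus $\partial_tU=\dv F$. Formula \eqref{chain}, with $\phi'(z)=(z^m-\eps)^+$ and $\eps\to0$, gives
\[
F_j\cdot\xi_j=\dv(f_j^mF_j)-\tfrac1{m+1}\partial_tf_j^{m+1}-f_j^m\nu_{f_j},
\]
and the analogous identity for $U$. Therefore $F_j\cdot\xi_j\to F\cdot\xi$ in distributions, and \eqref{struct} follows by weak lower semicontinuity. In the last two cases, $A_j(t,x,f_j)|\xi|^{p-2}\xi\to F_U$ strongly in $L^q_{loc}$. So, for test functions $\eta\ge0$,
\[
c\iint\eta|\xi_j-\xi|^p\le\iint\eta\big(F_j-A_j(t,x,f_j)|\xi|^{p-2}\xi\big)\cdot(\xi_j-\xi)\longrightarrow0,
\]
which implies $F=F_U$.
\end{proof}

\begin{prop}\label{exist}
Let $\mu\ge0$ be a Radon measure.
\begin{description}
\item[a)] If $\mu$ is finite, it is the trace of a nonnegative finite-mass solution with $T=\infty$.
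\item[b)] If $A=I$ and $\mu(B_\varrho)\le C\varrho^{\kappa/\sigma}$ for $\varrho\ge1$, then $\mu$ is the trace of a $D$-monotone tempered solution, for some $T>0$.
\end{description}
\end{prop}

\begin{proof}
First let $\mu=u_0\in C_c^\infty(\R^d)$. Write the flux in terms of $u$ and $\nabla u$, and truncate its dependence on $u$ to $[1/j,\sup u_0+1/j]$. The resulting operator is of Leray--Lions type. By \cite{Lions}, there is a weak solution $u_j$ in $(0,j)\times B_j$ with initial value $u_0+1/j$ and boundary value $1/j$. The maximum principle shows that the truncation is inactive. Testing with increasing functions of $u_j$ that vanish at $1/j$, we bound $\nabla u_j^m$ in $L^p$ and get $\|u_j(t)-1/j\|_{L^i}\le\|u_0\|_{L^i}$ for $i=1,2$. By \textbf{R1} and Lemma \ref{limits}, a subsequence converges to a bounded solution $u$ with trace $u_0$ and $\|u(t)\|_{L^i}\le\|u_0\|_{L^i}$. These bounds force $u(t)\to u_0$ in $L^2$, and then in $L^1$. If $A=I$, applying \eqref{L1} to $u$ and $D_ku$ with $k>1$ shows that $u$ is $D$-monotone.

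In general, approximate $\mu$ by truncation and mollification. The approximations are bounded in $L^1$ in case a) and in the norm $[\,\cdot\,]_1$ in case b). Proposition \ref{apriori}, \textbf{R1} and Lemma \ref{limits} give a limit solution with the stated bounds. Its trace is $\mu$ by \eqref{flux} and \eqref{id}, and $D$-monotonicity passes to the limit.
\end{proof}

\section{Liouville theorems for pairs of solutions}\label{s4}

\begin{defn}
Let $f_j,g_j$ be subsolutions in $(0,T_j)\times\R^d$ for a common coefficient $A_j$, where $T_j\to\infty$ and $\Lambda$ is fixed. Suppose that $(f_j,g_j)\to(U,V)$ locally uniformly, and that the defects of $f_j$, $g_j$ and $f_j\vee g_j$ tend to zero on compact sets. Then we call $(U,V)$ a \emph{limit pair}. It is \emph{ordered} if $U\le V$ everywhere or $V\le U$ everywhere.
\end{defn}

The pair is trivially ordered if $U$ or $V$ vanishes identically, so we exclude this case in the present section. By Lemma \ref{limits}, Remark \ref{pos} applies to $U$ and $V$. For $0<\eps<1/2$ and $z\ge0$, set
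\[
L=\log(1/\eps),\qquad \psi_\eps(z)=L^{-1}\log(1+z/\eps).
\]
As $\eps\to0$, $\psi_\eps\to1_{(0,\infty)}$ pointwise and boundedly on bounded sets.

\begin{lem}\label{log}
Let $f\ge g$ be subsolutions that take values in a compact interval $J\subset(0,\infty)$ on a cylinder $Q=[t_1,t_2]\times\overline B$. Let $\zeta\in C_c^1(B)$ with $0\le\zeta\le1$. With the notation of \eqref{lin},
\[
\int\zeta^2\psi_\eps(w(t_1))+cL\iint_Q\zeta^2S^{p-2}|\nabla\psi_\eps(w)|^2\le\int\zeta^2\psi_\eps(w(t_2))+\frac CL\iint_Q(1+S^p)+\frac{\nu_f(Q)}{\eps L},
\]
where $c,C>0$ depend only on $J,\zeta,m,p,\Lambda$.
\end{lem}

\begin{proof}
Put $\ell=\log(1+w/\eps)$. By \eqref{chain} and \eqref{lin},
\[
\partial_t\ell\ge\dv\frac G{w+\eps}+cS^{p-2}|\nabla\ell|^2-CS^p-\frac{\nu_f}\eps,\qquad \frac{|G|}{w+\eps}\le C\big(S^{p-2}|\nabla\ell|+S^{p-1}\big).
\]
Integrate against $\zeta^2$ over $Q$. Young's inequality absorbs the term $\zeta|\nabla\zeta|S^{p-2}|\nabla\ell|$, and we then divide by $L$.
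\end{proof}

\begin{lem}\label{crit}
Let $(U,V)$ be a limit pair and $Q_n=(t_n,t_n+1)\times B_n$, with $t_n\to\infty$. If $\nabla1_{\{V>U\}}=0$ in $\mathcal D'(Q_n)$ for every $n$, then the pair is ordered.
\end{lem}

\begin{proof}
Suppose that $V(s,y)>U(s,y)$. We may assume that $U(s,y)>0$. Indeed, otherwise Remark \ref{pos} gives $\{t:U(t,y)>0\}=(s_*,\infty)$ with $s\le s_*<\infty$, and $V(s_*,y)>0=U(s_*,y)$. We then replace $s$ by a time slightly larger than $s_*$.

Thus $V(s)>U(s)>0$ on a closed ball $\overline B$, and $U,V>0$ on $[s,\infty)\times\overline B$. Apply Lemma \ref{log} to $f_j\vee g_j\ge f_j$ on $[s,t]\times\overline B$. The integrals of $S^p$ are bounded by Lemma \ref{limits}. Letting $j\to\infty$ and then $\eps\to0$, we get $\int\zeta^2\le\int\zeta^21_{\{V(t)>U(t)\}}$. Hence $V(t)>U(t)$ a.e.\ in $B$ for all $t>s$.

If the pair were not ordered, there would also be a ball $B'$ in which $U(t)>V(t)$ a.e.\ for all large $t$. For large $n$, this contradicts the fact that $1_{\{V(t)>U(t)\}}$ is a.e.\ constant in $B_n$ for a.e.\ $t\in(t_n,t_n+1)$.
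\end{proof}

\subsection{The case $p=2$}

\begin{prop}\label{L2}
If $p=2$, every limit pair is ordered.
\end{prop}

\begin{proof}
Apply Lemma \ref{log} to $f_j\vee g_j\ge f_j$ on any compact cylinder in $\{U>0,V>0\}$, and let $j\to\infty$. By lower semicontinuity, $\iint\zeta^2|\nabla\psi_\eps((V-U)^+)|^2\le C/L$. Letting $\eps\to0$ shows that $\nabla1_{\{V>U\}}=0$ in $\{U>0,V>0\}$. We conclude by Remark \ref{pos} and Lemma \ref{crit}.
\end{proof}

\subsection{The case $p>2$}

Now the weight $S^{p-2}$ may vanish. The next estimate bounds it from below where the time derivative is not small.

\begin{lem}\label{ut}
Let $p>2$ and let $U\ge0$ be a solution for $A=I$. Then $\partial_tU=|\nabla U|^{(p-2)/2}\,Y$ in $\{U>0\}$, for some $Y\in L^2_{loc}(\{U>0\})$.
\end{lem}

\begin{proof}
We work on compact subsets of $\{U>0\}$. There $\nabla U$ is bounded, by \textbf{R1} and \textbf{R3}. Use \eqref{lin} with $f=U(t,x+he_i)$ and $g=U$. Then $S\le C$ and $|w|\le C|h|$. Formula \eqref{chain} with $\phi(z)=z^2$, tested with $\eta^2$, gives $\iint\eta^2S^{p-2}|\nabla w|^2\le Ch^2$. By \eqref{lin} again, $G/h=S^{(p-2)/2}Y_h$ with $Y_h$ bounded in $L^2_{loc}$. As $h\to0$, $S\to2|\nabla U|$ boundedly and in measure. Passing to a weak limit, we get $\partial_{x_i}F_U=|\nabla U|^{(p-2)/2}Y^i$ with $Y^i\in L^2_{loc}$. Since $\partial_tU=\dv F_U$, the lemma follows.
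\end{proof}

\begin{prop}\label{Lp}
Let $p>2$ and $A=I$. Let $U,V\ge0$ be solutions in $(0,\infty)\times\R^d$. Suppose that $U$ is $D$-monotone and that $D_kU\vee V$ is a solution for every $k\in[1,2]$. Then $(U,V)$ is ordered.
\end{prop}

\begin{proof}
Write
\[
U_k=D_kU,\qquad w_k=(V-U_k)^+,\qquad S_k=|\nabla(U_k\vee V)|+|\nabla U_k| .
\]
Each $(U_k,V)$ is a limit pair, obtained from a constant sequence. Choose $t_n\ge n$ such that $U,V>0$ on $[t_n,\infty)\times\overline B_{n+1}$. Fix $n$, and let $E=(1,2)\times Q_n$ in the variables $(k,t,x)$. The constants below depend on $n$ but not on $\eps$. We have $\int_ES_k^p\le C$, and Lemma \ref{log} gives
\begin{equation}\label{w}
\int_ES_k^{p-2}|\nabla\psi_\eps(w_k)|^2\le C/L .
\end{equation}
We claim that
\begin{equation}\label{claim}
\int_E|\nabla\psi_\eps(w_k)|\longrightarrow0\qquad\text{as }\eps\to0 .
\end{equation}

By Lemma \ref{ut}, $U_k$ has weak derivatives in $k$ and $t$. The definition of $D_k$ gives
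\[
U_k=k\,\partial_kU_k-\sigma t\,\partial_tU_k .
\]
The left-hand side has a positive lower bound on $E$. Hence, for some $c_1>0$, the set $E$ is covered up to a null set by
\[
E_1=\{|\partial_tU_k|\ge c_1\}\qquad\text{and}\qquad E_2=\{\partial_kU_k\ge c_1\}.
\]

On $E_1$, Lemma \ref{ut} gives $1\le CS_k^{(p-2)/2}|Y(k^\sigma t,x)|$. By the Cauchy--Schwarz inequality and \eqref{w},
\[
\int_{E_1}|\nabla\psi_\eps(w_k)|\le CL^{-1/2}.
\]

For $E_2$, note that $k\mapsto\psi_\eps(w_k)$ is nonincreasing, because $U$ is $D$-monotone. Therefore
\[
c_1\int_{E_2\cap\{w_k>0\}}\psi_\eps'(w_k)\le-\int_E\partial_k\psi_\eps(w_k)\le\iint_{Q_n}\psi_\eps(w_1)\le C .
\]
Also $|\nabla w_k|\le S_k$, so the Cauchy--Schwarz inequality and \eqref{w} give
\[
\int_E\psi_\eps'(w_k)|\nabla w_k|^p\le\int_ES_k^{p-1}|\nabla\psi_\eps(w_k)|\le CL^{-1/2}.
\]
Since $\nabla w_k=0$ a.e.\ on $\{w_k=0\}$, H\"older's inequality with weight $\psi_\eps'(w_k)$ yields
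\[
\int_{E_2}|\nabla\psi_\eps(w_k)|\le CL^{-1/(2p)} .
\]
This proves \eqref{claim}.

By Fatou's lemma along a sequence $\eps\to0$, for a.e.\ $k$ we have $\nabla1_{\{V>U_k\}}=0$ in $\mathcal D'(Q_n)$ for all $n$. For such $k$, the pair $(U_k,V)$ is ordered by Lemma \ref{crit}. We finish by letting $k\to1$ along values for which the order is the same.
\end{proof}

\section{Initial traces}\label{s5}

From now on we assume \textbf{A1} to \textbf{A4}. Let $u,v$ be tempered solutions of any sign, and put
\[
f=u^+,\qquad g=v^+,\qquad \lambda=\mu_{|u|}+\mu_{|v|}.
\]
The traces of $f$, $g$ and $f\vee g$ are bounded by $\lambda$. We denote their densities with respect to $\lambda$ by $\theta_1$, $\theta_2$ and $\theta_3$.

\begin{lem}\label{blow}
For $\lambda$-a.e.\ $x_0$ there are a limit pair $(U,V)$ and a nonzero measure $\lambda_0\ge0$, with $\lambda_0(B_\varrho)\le2\varrho^{\kappa/\sigma}$ for $\varrho\ge1$, such that:
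\begin{description}
\item[a)] $U$, $V$ and $U\vee V$ have traces $\theta_1(x_0)\lambda_0$, $\theta_2(x_0)\lambda_0$ and $\theta_3(x_0)\lambda_0$.
\item[b)] If $p>2$, then $U$ and $V$ are solutions for the coefficient $I$, tempered on $(0,1)$.
\item[c)] If $p>2$, $A=I$, $u,v\ge0$ and $u$ is $D$-monotone, then $(U,V)$ satisfies the hypotheses of Proposition \ref{Lp}.
\end{description}
\end{lem}

\begin{proof}
\emph{Choice of the point.} Let $\mathcal N$ consist of the defects of $f$, $g$ and $f\vee g$. In case c), add the defects of $D_ku\vee v$ for rational $k\in[1,2]$. For $\nu\in\mathcal N$ and small $\delta$, put $\nu^\delta=\nu((0,\delta)\times\cdot\,)$. By \eqref{id}, these are Radon measures on $\R^d$ that decrease to zero on compact sets as $\delta\to0$. Their derivatives with respect to $\lambda$ therefore decrease to zero $\lambda$-a.e.

By the differentiation theorem for Radon measures \cite[Ch.~1]{EG}, $\lambda$-a.e.\ $x_0$ is a Lebesgue point of $\theta_1,\theta_2,\theta_3$ and satisfies
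\begin{equation}\label{good}
\liminf_{r\to0}\frac{\lambda(B_r(x_0))}{r^d}>0,\qquad \lim_{\delta\to0}\limsup_{r\to0}\frac{\nu^\delta(B_r(x_0))}{\lambda(B_r(x_0))}=0\quad\text{for all }\nu\in\mathcal N .
\end{equation}
The first property holds because the derivative of Lebesgue measure with respect to $\lambda$ is finite $\lambda$-a.e.

Fix such a point and translate it to the origin. If $p>2$, we also pass to the time variable $\int_0^ta(s,0)\,ds$. This bi-Lipschitz change preserves traces, temperedness and \eqref{good}, and it is the identity in case c). It replaces $a$ by $a(t,x)/a(t,0)$. By \textbf{A4}, we may thus assume that $a(t,x)\to1$ as $(t,x)\to(0,0)$.

\emph{Choice of the scales.} By \eqref{good}, $r^{-d-1/\sigma}\lambda(B_r)\to\infty$ as $r\to0$. Choose $r_j\in[1/j,1]$ at which this function is at least half of its supremum over $[1/j,1]$. Then $r_j\to0$ and
\begin{equation}\label{doub}
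\lambda(B_{\varrho r_j})\le2\varrho^{d+1/\sigma}\lambda(B_{r_j})\qquad\text{for }1\le\varrho\le1/r_j .
\end{equation}
Set
\[
h_j=r_j^{-d}\lambda(B_{r_j}),\qquad \tau_j=h_j^{-\sigma}r_j^p,\qquad u_j(t,x)=h_j^{-1}u(\tau_jt,r_jx),
\]
and define $v_j,f_j,g_j$ in the same way. By \eqref{good}, $\tau_j\to0$.

Under this scaling, traces and defects are transported by the change of variables and divided by $\lambda(B_{r_j})$. By \eqref{doub}, a subsequence of the rescalings of $\lambda$ converges vaguely to a measure $\lambda_0$ with $\lambda_0(\overline B_1)\ge1$ and the stated growth. By \eqref{doub} and the Lebesgue point property, the traces of $f_j$, $g_j$ and $f_j\vee g_j$ converge to $\theta_i(0)\lambda_0$, $i=1,2,3$. By \eqref{good} and \eqref{doub}, the rescalings of each $\nu\in\mathcal N$ tend to zero on every set $(0,t)\times B_\varrho$.

\emph{Compactness.} We claim that, for $R\ge1$,
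\begin{equation}\label{Nj}
\limsup_{t\to0}\,[u_j(t)]_R\le CR^{-(p-1)/\sigma}+C'\tau_j^{1/\sigma},
\end{equation}
with constants independent of $j$ and $R$. For $R\le\varrho\le1/(2r_j)$, the integrals in $[u_j(t)]_R$ converge as $t\to0$, uniformly in $\varrho$. By \eqref{doub}, these radii contribute at most the first term. For $\varrho\ge1/(2r_j)$, the temperedness of $u$ gives the bound $C'r_j^{\kappa/\sigma}/\lambda(B_{r_j})=C'\tau_j^{1/\sigma}$. This proves \eqref{Nj}, and the same estimate holds for $v_j$.

For fixed $R$ and large $j$, Proposition \ref{apriori} thus applies on the time interval $(0,cR^{p-1})$, with bounds independent of $j$. By \textbf{R1}, a subsequence of $(f_j,g_j)$ converges locally uniformly in $(0,\infty)\times\R^d$ to a limit pair $(U,V)$, which inherits \eqref{sup}. Passing to the limit in \eqref{id} and using \eqref{flux}, we get
\[
\Big|\int U(t)\zeta\,dx-\theta_1(0)\int\zeta\,d\lambda_0\Big|\le C_\zeta\,t^{1/\kappa}\qquad\text{for }\zeta\in C^1_c(\R^d),\ t\le1 .
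\]
The same argument applies to $V$ and $U\vee V$, which proves a).

If $p>2$, the rescaled coefficients tend to $I$, so b) follows from Lemma \ref{limits}. In case c), $D_k$ commutes with the scaling. Hence $U$ is $D$-monotone, and Lemma \ref{limits} shows that $D_kU\vee V$ is a solution for rational $k\in[1,2]$. A second application of that lemma gives all $k\in[1,2]$.
\end{proof}

\begin{teor}\label{trace}
Assume \textbf{A1} to \textbf{A4}. Any two tempered solutions $u,v$ satisfy
\[
\mu_{u^+\vee v^+}=\mu_{u^+}\vee\mu_{v^+}.
\]
In particular, if $u,v\ge0$ have the same trace, then $u(t)-v(t)\to0$ in $L^1_{loc}$ as $t\to0$.
\end{teor}

\begin{proof}
The second assertion follows from the first, since $|u-v|=2(u\vee v)-u-v$. For the first, we must show that $\theta_3=\theta_1\vee\theta_2$ at every point $x_0$ given by Lemma \ref{blow}. By part a) of that lemma, this is true whenever $(U,V)$ is ordered. So the theorem holds for $p=2$ by Proposition \ref{L2}, and it holds in the situation of part c) by Proposition \ref{Lp}.

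Now let $p>2$, with general $A$, $u$ and $v$. By Proposition \ref{exist}, there is a $D$-monotone tempered solution $Z$ for the coefficient $I$ with trace $\lambda_0$. Write $\theta_i=\theta_i(x_0)$ and $D_0Z=0$. On a short time interval, $D_{\theta_1}Z$ and $U$ are nonnegative tempered solutions for $I$ with the same trace, and the first is $D$-monotone. The case already proved gives
\[
U(t)-D_{\theta_1}Z(t)\to0\qquad\text{and likewise}\qquad V(t)-D_{\theta_2}Z(t)\to0\qquad\text{in }L^1_{loc}.
\]
Since $D_{\theta_1}Z\vee D_{\theta_2}Z=D_{\theta_1\vee\theta_2}Z$, the trace of $U\vee V$ is $(\theta_1\vee\theta_2)\lambda_0$. As $\lambda_0\ne0$, we conclude that $\theta_3=\theta_1\vee\theta_2$.
\end{proof}

\section{Applications to PDEs with measure data}\label{s6}

\subsection{Well-posedness in the Wasserstein space}

\begin{teor}\label{T1}
Assume \textbf{A1} to \textbf{A4}. For every finite measure $\mu\ge0$, equation \eqref{eq} has exactly one nonnegative finite-mass solution in $(0,\infty)\times\R^d$ with trace $\mu$. Moreover:
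\begin{description}
\item[a)] Any two nonnegative finite-mass solutions in $(0,T)\times\R^d$ satisfy
\[
\int(u(t)-v(t))^+dx\le(\mu_u-\mu_v)^+(\R^d),\qquad 0<t<T .
\]
\item[b)] If $\mu_n\to\mu$ narrowly, the corresponding solutions satisfy $u_n(t)\to u(t)$ in $L^1(\R^d)$ for every $t>0$.
\item[c)] The map $(t,\mu)\mapsto u(t)$, with $u(0)=\mu$, is continuous from $[0,\infty)\times\mathscr P_q(\R^d)$ to $\mathscr P_q(\R^d)$.
\end{description}
\end{teor}

\begin{proof}
Existence is Proposition \ref{exist}. By \eqref{id} with $\zeta=1$ and Theorem \ref{trace},
\[
\int(u\vee v)(t)\,dx\le(\mu_u\vee\mu_v)(\R^d),\qquad \int v(t)\,dx=\mu_v(\R^d).
\]
Subtracting gives a), and hence uniqueness.

For b), the sequence $u_n$ is locally uniformly precompact by \eqref{glob} and \textbf{R1}. By Lemma \ref{limits}, \eqref{glob} and \eqref{id}, each limit is a finite-mass solution with trace $\mu$, so it equals $u$. Since the masses converge, the convergence holds in $L^1$.

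For c), joint narrow continuity follows from b), \eqref{glob} and \eqref{id}. It remains to prove that the $q$-th moments of $u(t)$ are uniformly integrable when $t\le t_0$ and $\mu$ ranges in a compact subset of $\mathscr P_q$. For $R\ge1$, let $e_R=\sup_{t\le t_0}\int_{|x|>R}u(t)$. By \eqref{tight}, $e_R\to0$ uniformly in $\mu$.

Repeat the proof of \eqref{kin}, now using \eqref{glob} and a cut-off that vanishes on $B_R$ and equals one outside $B_{2R}$. For $s\le t_0$ this gives
\[
\int_{s/2}^s\mathcal I\,dt\le Cs^{-d\gamma/\kappa}e_R,\qquad\text{where }\ \mathcal I(t)=\int_{\{|x|>2R,\ u(t)>0\}}|F_u|^qu^{1-q}\,dx .
\]
H\"older's inequality and a dyadic summation yield $\int_0^{t_0}\mathcal I^{1/q}dt\le Ce_R^{1/q}$. By \eqref{id} and H\"older's inequality, the function $y(t)=\int\min\{(|x|-2R)^+,n\}^q\,u(t)\,dx$ satisfies $y'\le q\,y^{1/p}\mathcal I^{1/q}$. Integrating and letting $n\to\infty$, we obtain
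\[
\big\|(|x|-2R)^+\big\|_{L^q(u(t)dx)}\le\big\|(|x|-2R)^+\big\|_{L^q(\mu)}+Ce_R^{1/q},
\]
which is the required uniform integrability.
\end{proof}

\begin{rem}
Theorem \ref{T1} applies to \eqref{fil} whenever $B$ is bounded, measurable and uniformly elliptic, and $P$ is measurable in $t$ with
\[
cz^{m-1}\le\partial_zP\le Cz^{m-1},\qquad |\partial_z^2P|\le Cz^{m-2}
\]
for some $m>1$. One takes $A=B\,\partial_zP/(mz^{m-1})$. The energy need not be displacement convex, nor continuous in time. On bounded time intervals, one may add a term $\dv(\rho\nabla\Psi)$, where $\Psi(t,\cdot)$ is a quadratic polynomial with coefficients integrable in time. Indeed, pulling $\rho$ back by the affine flow of $-\nabla\Psi$ gives an equation of the same class without drift.
\end{rem}

\subsection{Asymptotic behavior}

\begin{teor}\label{T2}
Let $p=2$ and assume \textbf{A1} and \textbf{A2}. If $u,v$ are nonnegative finite-mass solutions in $(0,\infty)\times\R^d$ with masses $M_u,M_v$, then
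\[
\lim_{t\to\infty}\|u(t)-v(t)\|_{L^1}=|M_u-M_v| .
\]
In particular, $u$ is asymptotic in $L^1$ to the unique nonnegative finite-mass solution with trace $M_u\delta_0$.
\end{teor}

\begin{proof}
The limit exists by \eqref{L1}. Put $u_j(t,x)=j^du(j^\kappa t,jx)$ and define $v_j$ likewise. This scaling is of the form \eqref{scal} and preserves mass. The defect of $u\vee v$ is finite by \eqref{id}, so the defect of $u_j\vee v_j$ tends to zero on $(s,\infty)\times\R^d$ for each $s>0$. By \eqref{glob} and \textbf{R1}, a subsequence converges to a limit pair $(U,V)$. By \eqref{tight}, the convergence at $t=1$ holds in $L^1$. The pair is ordered by Proposition \ref{L2}, so $\|U(1)-V(1)\|_{L^1}=|M_u-M_v|$.
\end{proof}

\subsection{The $p$-Laplacian without growth conditions}

\begin{teor}\label{T3}
Let $p>2$. Two nonnegative solutions of $\partial_tu=\dv(|\nabla u|^{p-2}\nabla u)$ in $(0,T)\times\R^d$ that have the same initial trace coincide.
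\end{teor}

\begin{proof}
Here $\sigma=p-2$. By \cite{DH} (see also \cite[Ch.~XI]{DiB}), on any shorter time interval every nonnegative solution is tempered and satisfies
\[
u\le Ct^{-d/\kappa}\jp x^{p/\sigma},\qquad |\nabla u|\le Ct^{-(d+1)/\kappa}\jp x^{2/\sigma}.
\]
Let $u,v$ be the two solutions and $w=u-v$. By Theorem \ref{trace}, the functions $u$, $v$ and $u\vee v$ have the same trace. Hence \eqref{id} and \eqref{flux} give $[w(t)]_1\le Ct^{1/\kappa}$ for small $t$.

We now finish as in \cite{DH}. Take $r=1+\frac1{2d}$ and $\omega(x)=(1+|x|^2)^{-n}$ with $n$ large. For small $t$,
\[
y(t):=\int|w(t)|^r\omega\,dx\le Ct^{(1-d(r-1))/\kappa}=Ct^{1/(2\kappa)} .
\]
The function $\phi(z)=(z^2+\delta^2)^{r/2}$ satisfies $(\phi')^2\le C\phi\phi''$ uniformly in $\delta$. For this equation, \eqref{lin} holds everywhere and without the terms $S^{p-1}|w|$ and $S^pw^2$. Moreover, $S^{p-2}\le Ct^{2/\kappa-1}\jp x^2$. So \eqref{chain} and Young's inequality give
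\[
\frac d{dt}\int\phi(w)\omega\le C\int S^{p-2}\phi(w)\frac{|\nabla\omega|^2}\omega\le Ct^{2/\kappa-1}\int\phi(w)\omega .
\]
By Gronwall's lemma and $\delta\to0$, we have $y(t)\le Cy(s)$ for $s<t$, with $C$ independent of $s$. Letting $s\to0$ shows that $w=0$.
\end{proof}

\subsection{Signed measures}

\begin{teor}\label{T4}
Assume \textbf{A1} to \textbf{A4}, and let $u,v$ be finite-mass solutions of any sign. Then
\[
\lim_{t\to0}\|u(t)-v(t)\|_{L^1}=|\mu_u-\mu_v|(\R^d).
\]
If $m=1$, or if \eqref{eq} is the porous medium equation $\partial_tu=\Delta(|u|^{m-1}u)$, then $\mu_u=\mu_v$ implies $u=v$.
\end{teor}

\begin{proof}
Theorem \ref{trace} for the pair $(u,-u)$ gives $\mu_{u^+}+\mu_{u^-}=\mu_{u^+}\vee\mu_{u^-}$. These two measures are therefore mutually singular, so $\mu_{u^\pm}=\mu_u^\pm$. The same holds for $v$. Now write
\[
|u-v|=\sum_\pm\big(2(u^\pm\vee v^\pm)-u^\pm-v^\pm\big)
\]
and apply Theorem \ref{trace} to $(u,v)$ and $(-u,-v)$. The trace of $|u-v|$ is $\sum_\pm|\mu_u^\pm-\mu_v^\pm|=|\mu_u-\mu_v|$. The total masses converge by \eqref{id} with $\zeta=1$, which proves the first assertion.

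If $m=1$, then $(F_u-F_v)\cdot\nabla(u-v)\ge0$. Hence $\|u(t)-v(t)\|_{L^1}$ is nonincreasing, by \eqref{chain} and \eqref{glob}. For the porous medium equation, $u$ and $v$ are bounded and $L^1$-continuous away from $t=0$. The same monotonicity is then the classical $L^1$-contraction for bounded integrable solutions \cite{BrC,Vazquez}.
\end{proof}

\begin{rem}
Assumption \textbf{A4} was used only to obtain constant coefficients in the blow-up, and we do not know whether it can be removed. Fast diffusion, exponents $p<2$, and the general confinement and interaction potentials of \cite{FV} are not treated here.
\end{rem}

\end{document}
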